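\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lm}[prop]{Lemma}
\newtheorem{df}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}

\title{Simply connected uniruled surfaces\\ which are not unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every positive characteristic we construct a smooth projective surface which is simply connected and uniruled, but not unirational. The surface is rationally chain connected without being rationally connected. The proof determines the rational curves on it, using Hermitian curves, additive polynomials and a descent on heights in function fields.
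\end{abstract}

\section{Introduction}

Let $Y$ be a smooth projective surface over an algebraically closed field $k$. One calls $Y$ unirational if it is dominated by $\PP^2$, and uniruled if it is dominated by $C\times\PP^1$ for some curve $C$. In characteristic zero only the first Betti number separates the two notions: a uniruled surface with $b_1=0$ is rational. In characteristic $p>0$, which we assume from now on, Zariski \cite{Za} found unirational surfaces which are not rational. The most one can expect of a uniruled surface with $b_1=0$ is therefore unirationality. Two intermediate properties will also play a role.

\begin{df}
$Y$ is rationally connected (resp.\ rationally chain connected) if two general points of $Y$ lie on a member of one algebraic family of irreducible rational curves (resp.\ of connected chains of rational curves).
\end{df}

Uniruled surfaces are supersingular, i.e.\ $\rho=b_2$ (Shioda \cite{Sh1}, see \cite[Theorem 9.8]{Li}). Shioda conjectured that a simply connected supersingular surface is unirational (cf.\ \cite{Sh2,Ch}). Much of the evidence comes from K3 surfaces. Supersingular Kummer surfaces are unirational \cite{Sh2}, and Katsura and Sch\"utt \cite{KS} parametrize them by purely inseparable maps of degree $p$ when $p$ is odd and $p\not\equiv1 \bmod 12$. Zou \cite{Zou} recently proved unirationality for all supersingular K3 surfaces of Artin invariant at most $9$.

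The general conjecture was disproved by Church \cite{Ch} in infinitely many characteristics. His surfaces fail to be unirational because they are not covered by rational curves. This leaves open what happens once the rational curves are there.

\begin{question}\label{q}
\begin{enumerate}
\item[(i)] Is every simply connected uniruled surface unirational?
\item[(ii)] Is every smooth projective rationally chain connected surface rationally connected?
\end{enumerate}
\end{question}

Both answers are affirmative in characteristic zero, the second one in any dimension \cite[IV.3.10]{Ko}. In characteristic $p$, part (i) holds if the rational curves are the fibres of a rational map to a curve: the base is then $\PP^1$, and Tsen's theorem applies after a purely inseparable base change. We show that in general both answers are negative.

\begin{thm}\label{main}
For every prime $p$ there is a smooth projective surface over $\mathbf F_p$ which, over any algebraically closed field of characteristic $p$, is
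\begin{enumerate}
\item[(i)] simply connected, uniruled and rationally chain connected;
\item[(ii)] not rationally connected, and hence not unirational.
\end{enumerate}
\end{thm}

Thus Shioda's conjecture fails in every characteristic, even among uniruled surfaces. The examples are explicit. For a power $q$ of $p$, let $Y^\circ\subset\Aff^3_{\tau,w,z}$ be given by
\begin{equation}\label{Y}
z-z^q=t\,w^{q+1}-t^{\frac{q^5+1}{q+1}}-t^{\frac{q^3+1}{q+1}},\qquad t=\tau-\tau^{q^5}.
\end{equation}
Its rational curves are governed by the affine curve
\begin{equation}\label{Gamma}
\Gamma:\quad E(g,b):=b^{q^3}+g+(bg-1)g^{q^2}=0,\qquad g\neq0,
\end{equation}
which has genus at least $2$. For $P=(g,b)\in\Gamma$ put
\[
w_P=g^{-q^3}+b^{q^3}t^{q-1}+g^{q^2}t^{(q-1)(q^2+1)},
\]
and let $\Phi(w)=t^{q-1}w^{q^2}$.

\begin{thm}\label{class}
There is an absolute constant $q_0$ such that for $q\geq q_0$ the rational curves on $Y^\circ$ are exactly
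\begin{enumerate}
\item[(i)] the lines contained in $\{t=0\}$;
\item[(ii)] the components of the curves $C_P^{i,j}=\{\Phi^i(w)=\Phi^j(w_P)\}$, where $P\in\Gamma(k)$ and $i,j\geq0$.
\end{enumerate}
\end{thm}

The curves in (ii) come from additive maps between curves of van der Geer--van der Vlugt type \cite{GV}. Related factorizations of additive polynomials appear in \cite{ITT}, and the example was suggested by the families with finite unitary monodromy of Katz and Tiep \cite{KT}. The operator $\Phi$ is a partial Frobenius map, as used in \cite{KS} and \cite{Ch}.

The main work is to exclude all other rational curves. Church's criterion cannot apply, since it rules out uniruledness. Instead we repeatedly expand a solution of \eqref{Y} in $k(u)$ over the subfield of $q$-th powers and compare heights. Linear dependence over $q$-th powers is a classical tool (cf.\ Garcia--Voloch \cite{GaV}). To avoid tracking constants we let $q\to\infty$ along an ultrafilter, a device familiar from Hrushovski \cite{Hr}; for this reason $q_0$ is not computed.

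Our results do not settle the unirationality of K3 surfaces of Artin invariant $10$. Nor do they decide whether every rationally connected surface is unirational.

\section{Preliminaries on heights}\label{s:prel}

Let $K=k(u)$, and let $\tau\in K$ satisfy $d\tau\neq0$. Put $t=\tau-\tau^{q^5}$ and $H=\deg t=q^5\deg\tau$. The form $dt=d\tau$ has fewer than $2\deg\tau$ zeros, counted with multiplicity. Hence $t$ has at least $H-4\deg\tau\geq H/2$ simple zeros. Set
\[
K'=K(s),\qquad s^{q+1}=t,\qquad s_i=s^{q^i}.
\]
The extension $K'/K$ is cyclic of degree $q+1$, and $ds\neq0$. The \emph{height} of $f\in K'$ is $h(f)=[K':k(f)]/H$, with $h(f)=0$ for constant $f$. Thus $h(s)=1$, $h(t)=q+1$ and $h(\tau)=(q+1)/q^5$.

Now suppose that such data $(k,\tau)$ are given for infinitely many prime powers $q$. Fix a non-principal ultrafilter on the set of these $q$; the words ``almost all $q$'' refer to it. Let $\cK_0\subset\cK$ be the ultraproducts of the fields $K\subset K'$. Their elements are sequences, identified when they agree for almost all $q$. The map $f\mapsto f^q$ is an endomorphism of $\cK$, and $1,s,s^2$ are linearly independent over its image $\cK^q$. Below, ``independent'' always means linearly independent over $\cK^q$.

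For a sequence $X$ of positive real numbers put
\[
\cH(X)=\{f\in\cK\mid h(f)=O(X)\},\qquad \cH_j=\cH(q^j)\quad(j\in\mathbf Z).
\]
Here $h(f)=O(X)$ means that $h(f)\leq CX$ for some constant $C$ and almost all $q$. Bounding pole divisors shows that $\cH(X)$ is a subfield which is algebraically closed in $\cK$. Each of the conditions $f^q\in\cH(X)$ and $f^{q+1}\in\cH(X)$ is equivalent to $f\in\cH(X/q)$. Note that $s_j\in\cH_j\setminus\cH_{j-1}$, $t\in\cH_1\setminus\cH_0$ and $\tau\in\cH_{-4}$.

An element of $s^j\cK_0$, with $j\in\mathbf Z$, is called \emph{homogeneous of weight $j$}. Since $s^q=t/s$, taking $q$-th powers changes the sign of the weight.

\begin{lm}\label{A}
Let $y_0,\dots,y_m\in\cH(X)$ be homogeneous, with $y_1,\dots,y_m$ independent and $y_0=\sum c_i^qy_i$. Assume that $X\geq q$, or that all $y_i$ have weight $0$. Then the $c_i$ are homogeneous elements of $\cH(X/q)$, and each $c_i^qy_i$ has the weight of $y_0$.
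\end{lm}

\begin{proof}
Let $j_i$ be the weight of $y_i$. If $X\geq q$, we may replace $y_i$ by $s_1^{j_i}y_i$ and $c_i$ by $s^{j_0-j_i}c_i$. So we can assume that all weights are $0$.

Work with a fixed $q$. The $c_i$ are unique, hence Galois invariant, hence in $K$. After multiplication by a common denominator, the $y_i$ become polynomials in $u$ of degree at most $N=\sum\deg y_i$. Write these polynomials as $\sum_{0\leq l<q}P_{il}^qu^l$, so that $\deg P_{il}\leq N/q$. The relation becomes the linear system $P_{0l}=\sum_ic_iP_{il}$, which has rank $m$. Cramer's rule gives $\deg c_i\leq mN/q$.
\end{proof}

We shall mostly use the following consequence.

\begin{lm}\label{B}
Let $y,y_0,\dots,y_m\in\cH(X)$ be homogeneous, with $y_1,\dots,y_m$ independent. Assume that $X\geq q$, or that all weights are $0$. If
\[
y_0=c^q\cdot y+\sum c_i^qy_i\qquad\text{with}\qquad c\notin\cH(X/q),
\]
then $y=\sum d_i^qy_i$, where all $d_i$ and all $cd_i+c_i$ are homogeneous elements of $\cH(X/q)$.
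\end{lm}

\begin{proof}
By Lemma \ref{A}, the elements $y,y_1,\dots,y_m$ are dependent, so $y=\sum d_i^qy_i$. Apply Lemma \ref{A} to this relation and to $y_0=\sum(cd_i+c_i)^qy_i$.
\end{proof}

In weight $0$, both lemmas hold with $q^2$ in place of $q$, by the same proof. When we apply Lemma \ref{B}, a dot marks the term $c^q\cdot y$. All terms of each relation below have the same weight, so homogeneity is automatic.

\begin{lm}\label{C}
Given finitely many nonzero homogeneous elements of $\cH_0$, there is for almost all $q$ a place $v$ of $K'$ at which $s$ has order $1$ and each of these elements has order equal to its weight. Consequently a nonzero homogeneous element of $\cH_0$ has weight $0$ if it lies in $\cK^q$, and weight $0$ or $1$ if it lies in $\cK^qs+\cK^q$.
\end{lm}

\begin{proof}
The elements have the form $s^jf$ with $f\in K$ of degree $O(H/q)$. Some simple zero of $t$ is therefore neither a zero nor a pole of any of these $f$. Take $v$ above it. The last assertion follows by reading orders modulo $q$.
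\end{proof}

Let $\partial=d/d\tau$. For $f\in K^*$, let $\nu(f)$ be $(q+1)/H$ times the number of distinct zeros of $f$ on $\PP^1$. Thus $\nu(f)\leq h(f)$.

\begin{lm}\label{D}
Let $j\geq-4$. Then $\partial$ preserves $\cH_j\cap\cK_0$. If $f\in\tau+\cK_0^q$ and $\nu(f)=O(q^j)$, then $f\in\cH_j$.
\end{lm}

\begin{proof}
Counting poles of $df/d\tau$ gives $h(\partial f)\leq2h(f)+2h(\tau)$. If $df=d\tau$, then a zero of $f$ of order $m$ is a zero of $d\tau$ of order at least $m-1$. Hence $h(f)\leq\nu(f)+2h(\tau)$.
\end{proof}

\section{A fibration in Hermitian curves}\label{s:surface}

In this section $q$ is an arbitrary power of $p$. We keep the notation $s^{q+1}=t$ and $s_i=s^{q^i}$, and we write
\[
R(t)=ss_5+ss_3=t^{\frac{q^5+1}{q+1}}+t^{\frac{q^3+1}{q+1}}.
\]
In terms of $x=sw$, equation \eqref{Y} reads
\begin{equation}\label{eq}
z-z^q=x^{q+1}-ss_5-ss_3,
\end{equation}
and $x^{q^2}=s\,\Phi(w)$.

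The closure of $Y^\circ$ in $\PP^2\times\Aff^1_\tau$ is the smooth surface
\[
zy^q-z^qy=t\,w^{q+1}-R(t)\,y^{q+1}.
\]
Its fibres with $t\neq0$ are smooth plane curves of degree $q+1$. Each fibre with $t=0$ consists of $q+1$ concurrent lines. By resolution of singularities we extend it to a smooth projective surface $Y\to\PP^1$ over $\mathbf F_p$, which we consider over $k$.

\begin{lm}\label{pi1}
$Y$ is simply connected.
\end{lm}

\begin{proof}
Let $Y'\to Y$ be a connected finite \'etale cover of degree $m$. It splits over the fibre $\tau=0$, because a union of concurrent lines is simply connected. Hence it splits over $k[[\tau]]$ by \cite[X.2.1]{SGA}, and so over the geometric generic fibre. In the Stein factorization $Y'\to C\to\PP^1$, the irreducible curve $C$ thus has degree at least $m$ over $\PP^1$. On the other hand, the section $y=w=0$ of $Y\to\PP^1$ lifts to $Y'$ and gives a section of $C\to\PP^1$. Therefore $m=1$.
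\end{proof}

\begin{lm}\label{genus}
$\Gamma$ is irreducible of geometric genus at least $2$.
\end{lm}

\begin{proof}
As a polynomial in $b$, $E$ is separable and Eisenstein at $g=0$. At the place above $g=0$, the function $b$ is a uniformizer and $g$ has order $q^3$. Since $g^{q^2+1}db+(1+bg^{q^2})dg=0$, the form $dg$ has order $q^3(q^2+1)$ there. By the Hurwitz formula, the canonical degree is at least $q^3(q^2+1)-2q^3>0$.
\end{proof}

Let $\Omega\supset k$ be a perfect field. For polynomials over $\Omega$ we write $f\equiv f'$ if $f-f'=\pi-\pi^q$ for a polynomial $\pi$ without constant term. Thus $cf^q\equiv c^{1/q}f$ if $c\in\Omega$ and $f$ has no constant term.

\begin{lm}\label{identity}
For $P=(g,b)\in\Gamma(\Omega)$ we have $t\,w_P^{q+1}-R(t)\equiv\lambda t$ in $\Omega[t]$, where
\begin{equation}\label{lambda}
\lambda=g^{-q^4-q^3}+b^{q^2}g^{-q^3}+b^{q^2+q}+b^qg^{1/q}+g^{(q+1)/q^2}.
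\end{equation}
\end{lm}

\begin{proof}
We have $sw_P=l_0s+l_1s_2+l_2s_4$ with $(l_0,l_1,l_2)=(g^{-q^3},b^{q^3},g^{q^2})$. Hence
\[
t\,w_P^{q+1}=\sum_{i,j=0}^2l_il_j^q\,s_{2i}s_{2j+1}.
\]
The term $(i,j)=(0,2)$ is $ss_5$. The terms $(0,1),(2,0),(1,2)$ are multiples of $ss_3$, $(ss_3)^q$, $(ss_3)^{q^2}$. Their sum is congruent to $ss_3$ times
\[
b^{q^4}g^{-q^3}+g^{q-q^3}+b^qg^q=\bigl(1+g^{-q^2}E(g,b)\bigr)^q=1.
\]
The terms $(0,0),(1,0),(1,1),(2,1),(2,2)$ are multiples of $t,t^q,\dots,t^{q^4}$, and they give the five summands of $\lambda$.
\end{proof}

\begin{prop}\label{ruled}
All components of the curves $C_P^{i,j}$ are rational. The surface $Y$ is uniruled and rationally chain connected.
\end{prop}

\begin{proof}
In $\Omega[\tau]$ we have $\lambda t\equiv\mu\tau$ with $\mu=\lambda-\lambda^{1/q^5}$. So on the curve $w=w_P$, a substitution $z=z'+\pi(\tau)$ with $\pi(0)=0$ turns \eqref{Y} into
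\begin{equation}\label{line}
z'-z'^q=\mu\tau.
\end{equation}
This is an affine line if $\mu\neq0$, and a union of affine lines otherwise.

On $C_P^{i,j}$ we have $(tw^{q+1})^{q^{2i}}=(tw_P^{q+1})^{q^{2j}}$. Hence \eqref{line} is again reached after translating $z$ by a polynomial in $\tau$ and $w$. Since $w$ is purely inseparable over $k(\tau)$, each component is purely inseparable over a line, and thus rational.

Now let $P$ be the generic point of $\Gamma$, and let $\Omega$ be the perfect closure of $k(\Gamma)$. The component of \eqref{line} through the origin yields a rational map $\Gamma'\times\Aff^1\dashrightarrow Y$ for some purely inseparable cover $\Gamma'$ of $\Gamma$. The constant term $g^{-q^3}$ of $w_P$ is not in $k$, so $w_P$ is transcendental over $k(\tau)$ and the map is dominant. Each curve of this family meets the line $\{\tau=z=0\}\subset Y^\circ$. Hence two general points of $Y$ are joined by two of these curves together with that line.
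\end{proof}

Lemma \ref{pi1} and Proposition \ref{ruled} prove Theorem \ref{main} (i).

\section{Descent}\label{s:descent}

We return to the fields $K\subset K'$ of Section \ref{s:prel}. The key to Theorem \ref{class} is the following statement.

\begin{prop}\label{key}
There is an absolute constant $q_0\geq3$ with the following property for $q\geq q_0$. Let $x\in s^\epsilon K$ with $\epsilon=\pm1$, and assume that $x$ is not a $q$-th power in $K'$. If \eqref{eq} has a solution $z\in K$, then $\epsilon=1$ and $x=sw_P$ for some $P\in\Gamma(k)$.
\end{prop}

Suppose that there are counterexamples for infinitely many $q$. We may assume that they have the same $\epsilon$, and we regard them as one solution $(x,z)$ in $\cK$. It suffices to show that
\begin{equation}\label{shape}
x=g^{-q^3}s+b^{q^3}s_2+g^{q^2}s_4\qquad\text{with}\quad g\in\cK_0^*,\ b\in\cK_0,
\end{equation}
and that $E(g,b)=0$. Indeed, for almost all $q$ we then obtain a point of $\Gamma(K)$, and $\Gamma(K)=\Gamma(k)$ by Lemma \ref{genus}.

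This section proves \eqref{shape} in five steps, one in each subsection:
\begin{enumerate}
\item $x=\alpha^qs+\beta^q$;
\item $\alpha=a^q$ and $\beta=A^qs+B^q$;
\item $a=g^{-q}$;
\item $A=0$ and $\epsilon=1$;
\item $B=b^qs+gs_2$.
\end{enumerate}
The equation $E(g,b)=0$ is derived in Section \ref{s:curve}. Symbols introduced within an argument by contradiction are released at its end.

\subsection{The first expansion}

Put $X=\max(h(x),q^4)$. Since $h(z-z^q)=qh(z)$, we have $z\in\cH(X)$. Write \eqref{eq} as
\[
z=x^qx-(s_4+s_2)^qs+z^q.
\]
If $x,s,1$ were independent, Lemma \ref{A} would put both $x$ and $s_4+s_2$ in $\cH(X/q)$, against the choice of $X$. Hence
\[
x=\alpha^qs+\beta^q,\qquad\alpha,\beta\in\cH(X/q).
\]
Here $\alpha\neq0$ because $x\notin\cK^q$. The weights of $\alpha$ and $\beta$ are $1-\epsilon$ and $-\epsilon$.

Put $c=\alpha x-s_4$ and $z_1=\beta x+z$. Then $z=(c-s_2)^qs+z_1^q$, so $c,z_1\in\cH(X/q)$ by Lemma \ref{A}. Moreover
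\begin{align}
c&=\alpha^q(\alpha s)+\beta^q\alpha-s_3^q,\label{c}\\
z_1&=\beta x+(c-s_2)^qs+z_1^q.\label{z1}
\end{align}

\subsection{The second expansion}

If $\alpha s,\alpha,1$ were independent, \eqref{c} and Lemma \ref{A} would give $\alpha,\beta,s_3\in\cH(X/q^2)$. This would again force $x,s_4\in\cH(X/q)$. Therefore
\[
1=e^q(\alpha s)+e'^q\alpha,\qquad e,e'\in\cH(X/q^2).
\]

\emph{Suppose that $e\neq0$.} Its weight is $2-\epsilon$. Put $f=e'/e$, $n=s+f^q$, $\gamma=\beta-\alpha f$ and $d=\alpha/e-s_3$. Then
\[
\alpha e^qn=1,\qquad x=\alpha^qn+\gamma^q,\qquad c=\gamma^q\alpha+d^q.
\]
As $n\notin\cK^q$, the elements $\alpha,1$ are independent, and so $\gamma,d\in\cH(X/q^2)$. Using $\alpha=e(s_3+d)$ we find $h(x)=O(q^4+X/q)$. Thus $X=O(q^4)$ and $e,d\in\cH_2$. Consider the identity
\begin{equation}\label{unit}
e^{q+1}\,n\,(s_3+d)=1.
\end{equation}
Since $(s_3+d)/s_1=t^{q^2-q}+d/s_1$, every zero of $s_1n=t+(sf)^q$ is a pole of $t$, of $e/s^{2-\epsilon}$ or of $d/s_1$. Lemma \ref{D} now gives $n\in\cH_2$.

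Rewrite \eqref{unit} as $(en)d=-s_2^q\cdot(en)+(1/e)^q$. Lemma \ref{B} in $\cH_2$ shows that $en=e_1^q$, where $e_1$ and $1/e-s_2e_1$ lie in $\cH_1$. Next,
\[
1/e-s_2e_1=-s_1^q\cdot e_1+(1/e_1)^qs+(f/e_1)^q.
\]
Lemma \ref{B} in $\cH_1$ gives $e_1=e_2^qs+e_3^q$, where $e_2$, $e_3$ and $e_4=1/e_1-s_1e_2$ lie in $\cH_0$. Thus
\[
(e_2^qs+e_3^q)(s_1e_2+e_4)=1.
\]
The weight of $e_1$ is $\epsilon-3$. So $e_2,e_3,e_4$ have the positive weights $4-\epsilon$, $3-\epsilon$, $3-\epsilon$. Both factors therefore vanish at a place given by Lemma \ref{C}, a contradiction.

Hence $e=0$, and $\alpha=a^q$ with $a$ of weight $\epsilon-1$. Put $d=a\beta-s_3$. Then $c=(a^{q+1})^qs+d^q$, so $a^{q+1},d\in\cH(X/q^2)$. From $\beta=(s_3+d)/a$ we again get $h(x)=O(q^4+X/q)$, that is, $X=O(q^4)$. In summary,
\[
a\in\cH_1,\qquad d\in\cH_2,\qquad z_1\in\cH_3,\qquad\beta\in\cH_3\setminus\cH_2.
\]

By \eqref{z1}, the element $\beta^q\cdot\beta+(c-s_2)^qs+z_1^q=z_1-a^{q^2}\beta s$ lies in $\cH_3$. Lemma \ref{B} gives
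\[
\beta=A^qs+B^q,\qquad A,B\in\cH_2.
\]
Now \eqref{z1} becomes $z_1=(Aa^q)^qs^2+c_1^qs+z_2^q$, where
\[
c_1=A\beta+Ba^q+c-s_2,\qquad z_2=B\beta+z_1.
\]
By Lemma \ref{A}, $c_1,z_2\in\cH_2$. We record the resulting relations:
\begin{gather}
d=A^q(as)+B^qa-s_2^q,\label{ra}\\
A\beta+(a^{q+1})^qs+d^q\in\cH_2,\label{rb}\\
z_2=B\beta+(Aa^q)^qs^2+c_1^qs+z_2^q.\label{rc}
\end{gather}

\subsection{The coefficient $a$}

Since $s_2\notin\cH_1$, relation \eqref{ra} and Lemma \ref{A} show that $as,a,1$ are dependent. They lie in $\cH_1$, so
\[
1=e^q(as)+g^qa,\qquad e,g\in\cH_0.
\]

\emph{Suppose that $e\neq0$.} Put $f=g/e$, $n=s+f^q\in\cH_1$, $\gamma=B-Af$ and $d'=A/e-s_2$. Then
\[
ae^qn=1,\qquad\beta=A^qn+\gamma^q,\qquad d=\gamma^qa+d'^q.
\]
As $a,1$ are independent, $\gamma,d'\in\cH_1$. In particular $A=e(s_2+d')\notin\cH_1$. Discarding the terms $A\gamma^q,B\gamma^q\in\cH_2$ from \eqref{rb} and \eqref{rc}, we see that
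\[
A^q\cdot(An)+(a^{q+1})^qs+d^q\qquad\text{and}\qquad A^q\cdot(Bn)+(Aa^q)^qs^2+c_1^qs+z_2^q
\]
lie in $\cH_2$. Lemma \ref{B} provides $A_0,A_1,B_2\in\cH_1$ such that
\[
An=A_1^qs+A_0^q,\qquad\omega:=AA_1+a^{q+1}\in\cH_1,\qquad AB_2+Aa^q\in\cH_1.
\]
Multiplying the last relation by $a$ gives $(aB_2+\omega)A-A_1A^2\in\cH_1$. Since $A$ is transcendental over $\cH_1$, we get $A_1=0$. Hence $a^{q+1}\in\cH_1$, i.e.\ $a\in\cH_0$.

Furthermore $(en)d'=-s_1^q\cdot(en)+A_0^q$ lies in $\cH_1$, so $en\in\cK^q$ by Lemma \ref{B}. Then $e/a=e^q(en)$ is a nonzero element of $\cH_0\cap\cK^q$ of weight $1$. This contradicts Lemma \ref{C}.

Hence $e=0$ and $a=g^{-q}$, where $g\in\cH_0$ has weight $\epsilon-1$.

\subsection{The coefficient $A$}

Put $d_1=B/g-s_2$. By \eqref{ra} we have $d=(A/g)^qs+d_1^q$, so $A,d_1\in\cH_1$. In particular $B=gs_2+gd_1\notin\cH_1$. Relation \eqref{rb} now says that $B^q\cdot A+(a^{q+1})^qs+d^q\in\cH_2$. By Lemma \ref{B},
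\begin{equation}\label{AA}
A=A_1^qs+A_0^q,\qquad BA_1+a^{q+1}\in\cH_1,\qquad BA_0+d\in\cH_1.
\end{equation}
Since $A\in\cH_1$, Lemma \ref{A} gives $A_0,A_1\in\cH_0$. Substituting for $B$, $a$ and $d$, we find that
\[
s_1^q\cdot(gA_1)+(g^{-q-1})^q\qquad\text{and}\qquad s_1^q\cdot(gA_0)+(A/g)^qs+d_1^q
\]
lie in $\cH_1$. By Lemma \ref{B}, $gA_1\in\cK^q$ and $gA_0\in\cK^qs+\cK^q$. But $A$ has weight $1+\epsilon$, so $gA_1$ and $gA_0$ have weights $-1$ and $-2$. Both vanish by Lemma \ref{C}, and thus $A=0$.

Now \eqref{AA} gives $d_1\in\cH_0$ and $g^q\in\cH_0$. By Lemma \ref{C}, $g^q$ has weight $0$, which means that $\epsilon=1$. Setting $e=gd_1/s$, we have shown that
\[
x=g^{-q^3}s+B^{q^2},\qquad B=es+gs_2,\qquad g\in\cH_{-1}\cap\cK_0,\quad e\in\cH_0\cap\cK_0.
\]

\subsection{The coefficient $B$}

Relation \eqref{rc} has become $z_2=B^q\cdot B+c_1^qs+z_2^q$. By Lemma \ref{B}, $B=B_1^qs+B_0^q$, where $B_0$, $B_1$, $c_2=BB_1+c_1$ and $z_3=BB_0+z_2$ lie in $\cH_1$. Moreover
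\begin{equation}\label{z3}
z_3=BB_0+c_2^qs+z_3^q.
\end{equation}

Apply Lemma \ref{B} in $\cH_1$ to $es=-s_1^q\cdot g+B_1^qs+B_0^q$. We obtain
\[
g=g_1^qs+g_0^q,\qquad es=b^qs+(B_0-s_1g_0)^q,\qquad b:=B_1-s_1g_1,
\]
where $g_0$, $g_1$, $b$ and $B_0-s_1g_0$ lie in $\cH_0$. Their weights are $0,1,0,-1$. If the last one were nonzero, it would have a pole at a place given by Lemma \ref{C} where $es-b^qs$ is regular. Hence $B_0=s_1g_0$ and $e=b^q$. This proves \eqref{shape}.

\section{The parameter curve}\label{s:curve}

We keep the notation of Section \ref{s:descent}. To complete the proof of Proposition \ref{key}, it remains to show that $E(g,b)=0$.

Put $G=g_1/s\in\cK_0$. Then $g=G^qt+g_0^q$. Thus $G^q=\partial g$, and $G\in\cH_{-2}$ by Lemma \ref{D}. Let
\[
y=B_1+a^q=b+Gt+g^{-q^2}\in\cH_1.
\]
The definitions of $c_1$ and $c_2$ give
\[
c_2-y\,e\,s=s_1^q\cdot(yg-1)+(a^{q+1})^qs+(d_1^q)^q\in\cH_1.
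\]
By Lemma \ref{B}, $yg-1=(rs)^qs+y_0^q$ with $r,y_0\in\cH_0\cap\cK_0$, and the elements
\[
\kappa:=rt+g^{-q^2-q}\qquad\text{and}\qquad s_1y_0+d_1^q=s_1\bigl(y_0+(e/g)^q\bigr)
\]
lie in $\cH_0$. The second one has weight $-1$, but is regular at a place given by Lemma \ref{C}. So it is zero. Hence $(e/g)^q=-y_0\in\cH_0$, which gives $b\in\cH_{-2}$. Also $c_2=(yb^q+\kappa^q)s$.

The formula for $yg-1$ now reads
\begin{equation}\label{E}
E(g,b)=t\,g^{q^2}(r^q-gG).
\end{equation}
We shall prove that $r=G=0$.

From here on all elements have weight $0$, so Lemmas \ref{A} and \ref{B} apply in every $\cH_j$. Put
\[
\theta_j=-\tau^{q^{j+4}}\in\cH_j\setminus\cH_{j-1}\qquad(-2\leq j\leq1),
\]
so that $\theta_j^q=\theta_{j+1}$ and $t=\tau+\theta_1$.

Lemma \ref{B}, applied to $\kappa-r\tau=\theta_0^q\cdot r+(g^{-q-1})^q\in\cH_0$, gives $r=r_1^q$ with $r_1$ and $\theta_0r_1+g^{-q-1}$ in $\cH_{-1}$. Multiplying by $g$, we get $\theta_{-1}^q\cdot(r_1g)+(1/g)^q\in\cH_{-1}$. A second application yields
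\begin{equation}\label{r}
r=r_1^q,\qquad r_1g=r_2^q,\qquad1/g=\kappa_2-r_2\theta_{-1},\qquad r_2,\kappa_2\in\cH_{-2}.
\end{equation}

Next, \eqref{z3} shows that
\[
z_3-g_0b^qt=t^q\cdot(g_0g)+(yb^q+\kappa^q)^qt+z_3^q\in\cH_1.
\]
By Lemma \ref{B}, $g_0g\in\ell^qt+\cK^q$ for some $\ell$ with $t\ell+yb^q+\kappa^q\in\cH_0$. Here $\ell^q=\partial(g_0g)$, so $\ell\in\cH_{-1}$. Inserting $y$ and $t=\tau+\theta_1$, we find
\[
\theta_0^q\cdot(\ell+Gb^q)+(bg^{-q}+\kappa)^q\in\cH_0.
\]
Lemma \ref{B} gives
\begin{equation}\label{m}
\ell+Gb^q=m^q,\qquad\theta_0m+bg^{-q}+\kappa\in\cH_{-1},
\end{equation}
and the first equation shows that $m\in\cH_{-2}$. There are three cases to exclude.

\subsection{The case $r=0$, $G\neq0$}

By \eqref{r}, $g\in\cH_{-2}$, and so $G\in\cH_{-3}$. Dividing \eqref{E} by $g^{q^2}$ and differentiating, we get
\[
-t\,\partial(gG)=gG+\partial(bg)+G^qg^{-q^2}\in\cH_0.
\]
As $t\notin\cH_0$, this forces $\partial(gG)=0$. Since $\partial g\neq0$, it follows that $\partial G\neq0$. Hence $G,1$ are independent.

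The element $g_2=g_0+G\theta_0$ satisfies $g_2^q=g-G^q\tau\in\cH_{-2}$. Therefore $\ell^q=\partial(g_0g)=\partial(g_2g)\in\cH_{-2}$. Lemma \ref{A}, applied to $\ell=m^q-b^qG\in\cH_{-3}$, gives $b\in\cH_{-4}$. But then $E(g,b)\in\cH_0$, and \eqref{E} yields the contradiction $t\in\cH_0$.

\subsection{The case $r\neq0$, $G=0$}

Here $\partial g=0$, and differentiating \eqref{E} gives $g\,\partial b=r^q$. Thus $\partial b\neq0$, $r\in\cH_{-2}$ and $r_1\in\cH_{-3}$. Differentiate the second relation of \eqref{m}, using $\partial\kappa=r$ and $g^{-q}=\kappa_2^q-r_2^q\theta_0$. This gives
\[
\theta_0\,(\partial m-r_2^q\,\partial b)\in\cH_{-1}.
\]
The second factor lies in $\cH_{-1}$, so it vanishes. Hence $r_2^q\in\cH_{-2}$ and $g=r_2^q/r_1\in\cH_{-2}$. Since $r_2\neq0$, \eqref{r} yields the contradiction $\theta_{-1}\in\cH_{-2}$.

\subsection{The case $r\neq0$, $G\neq0$}

Write $g=G^qn$, where $n=\tau+\varphi^q$ and $\varphi=\theta_0+g_0/G$. By \eqref{r}, every zero of $n$ is a pole of $G$, $\kappa_2$, $r_2$ or $\tau$. So $n\in\cH_{-2}$ by Lemma \ref{D}. Lemma \ref{B}, applied in $\cH_{-2}$ to $n\kappa_2=\theta_{-2}^q\cdot(nr_2)+(1/G)^q$, gives
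\begin{equation}\label{G}
nr_2=r_3^q,\qquad n\kappa_2=\kappa_3^q,\qquad1/G=\kappa_3-r_3\theta_{-2},\qquad r_3,\kappa_3\in\cH_{-3}.
\end{equation}
Since $r_3\neq0$, we have
\begin{equation}\label{big}
G\notin\cH_{-3}.
\end{equation}

Put $b'=b+\tau G\in\cH_{-2}$. Then \eqref{E} takes the form
\[
b^{q^3}+G^qn+g^{q^2}\bigl(G^q(nb'+\theta_0^q\cdot(nG))-1\bigr)=r_2^{q^3}\bigl(n+(\theta_0-\varphi)^q\bigr).
\]
So $nb'+\theta_0^q\cdot(nG)\in\cK^qn+\cK^q$, and Lemma \ref{B} in $\cH_{-2}$ gives
\[
nG=u_1^qn+u_2^q,\qquad nb'=b_1^qn+b_2^q,\qquad u_1,u_2,b_1,b_2\in\cH_{-3}.
\]
We compare the coefficients of $n$ and $1$ and take $q$-th roots. This yields
\begin{gather}
b_1=-\theta_{-1}^q\cdot u_1+r_1^q(1/G)-(1/g)^q,\label{I1}\\
G^{q^2}n^q(Gb_2+\theta_0Gu_2-1)+(b-\theta_{-2}r_2)^{q^2}=-r_2^{q^2}\varphi.\label{I0}
\end{gather}

\begin{lm}\label{last}
We have $n\in\cH_{-4}$ and $\nu(G)=O(q^{-4})$. Moreover $n^q(Gb_*-1)\in\cK_0^{q^2}$ for some $b_*\in\cH_{-3}$.
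\end{lm}

\begin{proof}
\emph{First assume that $G\notin\cK^q$.} Then $1/G$ and $1$ are independent. Lemma \ref{B}, applied to \eqref{I1} in $\cH_{-2}$, gives $u_1=u_3^q+u_4^q/G$, where $u_3$, $u_4$ and
\begin{align*}
\theta_{-1}u_3+1/g&=\kappa_2+\theta_{-1}(u_3-r_2),\\
r_1-\theta_{-1}u_4&=r_2^q\kappa_2-\theta_{-1}(u_4+r_2^{q+1})
\end{align*}
lie in $\cH_{-3}$. As $\theta_{-1}\notin\cH_{-2}$, the first line forces $u_3=r_2$. Then $r_2^q\in\cH_{-2}$, and the second line forces $u_4=-r_2^{q+1}$. Hence $r_2\in\cH_{-4}$, and
\[
u_1=r_2^q\,(1-r_2^{q^2}/G)\neq0,\qquad b_1=-\kappa_2^q\,(1-r_2^{q^2}/G).
\]
It follows that $(\kappa_3/r_3)^{q^2}=-b_1/u_1\in\cH_{-3}$. Lemma \ref{A}, applied in $\cH_{-4}$ to $1/r_2=(1/r_3)^q\tau+(\varphi/r_3)^q$, gives $r_3,\varphi\in\cH_{-5}$. Therefore $n\in\cH_{-4}$ and $\kappa_3\in\cH_{-5}$. By \eqref{G}, the zeros of $G$ are poles of $\kappa_3$, $r_3$ or $\tau$, so $\nu(G)=O(q^{-4})$.

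Put $b_*=b_2+(\kappa_3/r_3)^{q^2}u_2$. Inserting $\theta_0=(\kappa_3/r_3)^{q^2}-(r_3G)^{-q^2}$ into \eqref{I0}, we get
\[
G^{q^2}\cdot\bigl(n^q(Gb_*-1)\bigr)+(b-\theta_{-2}r_2)^{q^2}=n^qGu_2\,r_3^{-q^2}-r_2^{q^2}\varphi\in\cH_{-2}.
\]
By \eqref{big}, the version of Lemma \ref{B} for $q^2$ gives the last assertion.

\emph{Now assume that $G\in\cK^q$.} Then $G=u_1^q$ and $u_2=0$. Lemma \ref{B}, applied to \eqref{I1} in $\cH_{-3}$, gives $u_1=u_3^q$, where $u_3$ and
\begin{equation}\label{b3}
b_3:=r_1/u_1-1/g-\theta_{-1}u_3=r_1/u_1-\kappa_2+\theta_{-1}(r_2-u_3)
\end{equation}
lie in $\cH_{-4}$. In particular $\nu(G)=\nu(u_3)=O(q^{-4})$. Multiplying by $n$, we get
\[
nb_3=-\theta_{-2}^q\cdot(nu_3)+\bigl((r_2/u_3-1)/G\bigr)^q\in\cH_{-2},
\]
so $nu_3=u_4^q$ by Lemma \ref{B}. Lemma \ref{A}, applied in $\cH_{-4}$ to $1/u_3=(1/u_4)^q\tau+(\varphi/u_4)^q$, gives $\varphi\in\cH_{-5}$. Thus $n\in\cH_{-4}$.

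Take $b_*=b_2$. By \eqref{I0},
\[
n^q(Gb_*-1)=\bigl((\theta_{-2}r_2-b)/G\bigr)^{q^2}-(r_2/G)^{q^2}\varphi.
\]
It remains to see that $\varphi$ is a $q^2$-th power. Suppose not. The left side lies in $\cH_{-2}$, so the version of Lemma \ref{A} for $q^2$ gives $r_2/G\in\cH_{-4}$. Then $r_1=(r_2/G)^q/n\in\cH_{-3}$, and \eqref{b3} forces $r_2=u_3$. Hence $G\in\cH_{-4}$, against \eqref{big}.
\end{proof}

By Lemma \ref{last}, $n^qGb_*=n'^q$ for some $n'\in\tau+\cK_0^q$. In particular $n'$ and $b_*$ are nonzero. A zero of $n'$ which is not a zero of $n$ or of $G$ is a zero of $b_*$ of order at least $q$. Therefore
\[
\nu(n')\leq\nu(n)+\nu(G)+h(b_*)/q=O(q^{-4}).
\]
Lemma \ref{D} gives $n'\in\cH_{-4}$. So $G=(n'/n)^q/b_*\in\cH_{-3}$, which contradicts \eqref{big}.

All three cases are impossible. Thus $r=G=0$, and $E(g,b)=0$ by \eqref{E}. This completes the proof of Proposition \ref{key}.\qed

\section{Rational curves}\label{s:final}

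We now fix $q\geq q_0$, with $q_0$ as in Proposition \ref{key}.

\subsection{Proof of Theorem \ref{class}}

The listed curves are rational by Proposition \ref{ruled}. Conversely, let $C\subset Y^\circ$ be a rational curve. The fibres with $t\neq0$ are smooth of positive genus, so if $\tau$ is constant on $C$, then $C$ is one of the lines in $\{t=0\}$.

Otherwise let $K$ be the separable closure of $k(\tau)$ in $k(C)$. This is a rational function field in which $d\tau\neq0$. Form $K'=K(s)$, and put $x=sw\in k(C)(s)$. For large $i$, the element $x'=x^{q^{2i}}$ lies in $sK$. The difference $x'^{q+1}-x^{q+1}$ has the form $\pi-\pi^q$ with $\pi\in k(C)$. Hence $x'$ satisfies \eqref{eq} with some $z'\in k(C)$. As $z'$ is separable over $K$, it lies in $K$.

We have $x'\neq0$. Otherwise $z'-z'^q=-R(t)$. With $D=\deg R=(q^5+1)/(q+1)$, the function $\partial z'=-R'(t)$ would then have degree $(D-1)H$. This exceeds the bound $2\deg z'+2\deg\tau=2DH/q+2H/q^5$.

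So $x'$ is nonconstant, and we can write $x'=x_0^{q^l}$ with $x_0\in K'\setminus K'^q$. The Galois action shows that $x_0\in s^\epsilon K$ with $\epsilon=(-1)^l$. As before, $x_0$ satisfies \eqref{eq} with a suitable $z\in K$. By Proposition \ref{key}, $l=2j$ is even and $x_0=sw_P$ with $P\in\Gamma(k)$. Dividing $x^{q^{2i}}=(sw_P)^{q^{2j}}$ by $s$ gives $C\subset C_P^{i,j}$.\qed

\subsection{Proof of Theorem \ref{main}}

Given $p$, choose a power $q\geq q_0$ of $p$. Part (i) was proved in Section \ref{s:surface}.

Suppose that $Y$ is rationally connected. This property persists under extension of the ground field, so we may assume that $k$ is uncountable. Let $U=Y^\circ\setminus\{t=0\}$. The pairs of points of $U$ lying on an irreducible rational curve then contain a dense open subset of the fourfold $U\times U$. By Theorem \ref{class}, all such pairs belong to the countably many constructible sets
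\[
\bigcup_{P\in\Gamma}C_P^{i,j}\times C_P^{i,j}\qquad(i,j\geq0).
\]
Each of these has dimension at most $3$, a contradiction. Finally, a unirational surface is rationally connected by the images of lines. This proves (ii).\qed

\medskip

We end by observing that it is the base change $t=\tau-\tau^{q^5}$ which destroys unirationality.

\begin{prop}
The surface $z-z^q=t\,w^{q+1}-R(t)$ in $\Aff^3_{t,w,z}$ is unirational. Thus $Y^\circ$ is a Galois cover, with group $(\mathbf F_{q^5},+)$, of a unirational surface.
\end{prop}

\begin{proof}
We first show that the function $\lambda^{q^2}$ from \eqref{lambda} has a zero on $\Gamma$. At the place $g=0$, the first summand of $\lambda$ has a pole of higher order than the others. At a pole of $g$, normalized by $v(g)=-1$, equation \eqref{Gamma} gives $v(b)=1$ or $v(b)=-(q^2+1)/(q^3-1)$. In these cases the fifth, respectively the third, summand has a pole of higher order than the others. So $\lambda^{q^2}$ has a pole at every point at infinity of $\Gamma$, and it must vanish at some $P\in\Gamma(k)$.

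Substitute $x=sw_P+\xi^{q^6}$ in \eqref{eq}, where $\xi$ is a new variable. By Lemma \ref{identity} and the rule $cf^q\equiv c^{1/q}f$,
\[
x^{q+1}-R(t)\equiv\xi^{q+1}+s\,M(\xi)\qquad\text{in }k[s,\xi],
\]
where $M$ is an additive polynomial with leading term $g^{-q^3}\xi^{q^7}$. The surface $z'-z'^q=\xi^{q+1}+sM(\xi)$ is rational, since its equation is linear in $s$. It dominates the given surface through $t=s^{q+1}$, $w=x/s$ and a translation of $z'$.
\end{proof}

\end{document}
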